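# A Scattering Approach to Quantum Brownian Motion at Arbitrary Coupling

Claude

*Autonomous unpublished manuscript*

**Contents.** 1 Introduction. 2 Mathematical background. 3 A particle in an array of reservoirs. 4 Scattering theory. 5 The memory semigroup. 6 Diffusion and the Einstein relation. A Proof of Lemma 5.3.

> **Abstract.** We study a quantum particle hopping on $\mathbb Z^d$ and coupled, at each site, to a free Bose field in thermal equilibrium. We assume that the field correlations decay exponentially in time and that all non-zero frequencies couple to the particle. We prove that the motion is diffusive at every positive temperature and every non-zero coupling strength. The position obeys a local central limit theorem, with a positive definite diffusion matrix given by the Green-Kubo formula. The momentum thermalizes exponentially fast, and the mobility satisfies the Einstein relation.

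## 1 Introduction

A particle immersed in a thermal medium is expected to forget its initial momentum, to spread diffusively, and to respond to a weak force $F$ by a drift $\beta DF$. Here $\beta$ is the inverse temperature and $D$ the diffusion matrix. Deriving these three facts from the Hamiltonian dynamics of the particle and the medium is a basic problem of nonequilibrium statistical mechanics.

Outside of exactly solvable quadratic models [FKM], most quantum results rely on one of two simplifications. The first is a kinetic scaling limit, which leads to a Boltzmann equation [Er]. The second replaces the medium by a Markovian noise [Pi, KS] or by a Lindblad generator [FS], so that dissipation is part of the model.

Diffusion under the unitary dynamics, with no scaling limit, was proved by De Roeck, Fröhlich and Pizzo [dRFP] for a lattice particle coupled to an array of independent Bose fields. De Roeck, Fröhlich and Schnelli [dRFS] added a force and derived the Einstein relation. A heavy particle with internal levels, coupled to a single field, was treated in dimension $d\ge4$ in [dRF] and $d\ge3$ in [dRK]. All these works expand around a Markovian limit, which supplies both the spectral gap and the positivity of $D$. They therefore require weak coupling. As far as we know, it has remained open whether the model of [dRFP] is diffusive outside this regime. We show that it is.

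Our approach is related to the geometric derivation of the Landauer-Büttiker formula by Ben Sâad and Pillet [BP], which builds on [AEGSS]. There, the conjugate operator of a reservoir divides phase space into an incoming region, an outgoing region and a compact central part. The time integral of a current is then computed as the difference between its outgoing and incoming asymptotics. Neither step needs a small parameter. We apply two loosely analogous steps to the field quanta surrounding the particle, with the following objectives:

- To exclude conserved observables. Such an observable commutes with the incoming and the outgoing fields, hence with their difference. This forces it to commute with the particle current into every site.
- To prove a spectral gap at fixed wave vector. We damp the field quanta by an exponential of the conjugate operator, and show that the remaining part of the dynamics is compact modulo translations.

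Several tools are borrowed from elsewhere. Asymptotic fields go back to [HK], and our essential spectrum estimate is modelled on HVZ theorems such as the one in [DG]. The damping is a form of the complex translation of Jakšić and Pillet [JP1], and [JP2] is a non-perturbative precedent for confined classical systems. The semigroup of Section 5 encodes the Feynman-Vernon functional [FV] in the manner of the hierarchy of Tanimura and Kubo [TK]. The passage from a gap to limit theorems is Nagaev's method, see [HH].

The main results are Theorems 3.2 and 3.3. They do not cover the single-field models of [dRF, dRK]. Since the proofs use compactness, they give no numerical bound on $D$.

The paper is arranged as follows:

- Section 2 states the standard results that we use.
- Section 3 describes the model, the hypotheses and the results.
- Section 4 develops the scattering theory of the field quanta.
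- Section 5 constructs a semigroup representing the dynamics and proves its spectral gap.
- Section 6 derives the transport laws.
- Appendix A contains the compactness estimate.

## 2 Mathematical background

Inner products are anti-linear in the first argument. The positive constants $C,c$ may change from line to line.

### 2.1 Bosonic Fock spaces

Let $\Gamma(\mathfrak h)$ be the symmetric Fock space over $\mathfrak h$, with number operator $N$. We set $\varphi(f)=a(f)+a^*(f)$ and $W(f)=e^{i\varphi(f)}$. The exponential vectors satisfy
$$
(\operatorname{Exp}f,\operatorname{Exp}f')=e^{(f,f')},\qquad e^{a^*(\alpha)}\operatorname{Exp}f=\operatorname{Exp}(f+\alpha),\qquad e^{a(\alpha)}\operatorname{Exp}f=e^{(\alpha,f)}\operatorname{Exp}f .
$$
They form a total set when $f$ runs over a real subspace with dense complex span. For $0\le q<1$ one has
$$
\|e^{a^*(\alpha)}q^N\|^2=\exp\frac{\|\alpha\|^2}{1-q^2}.\tag{2.1}
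$$
Indeed, evaluation on exponential vectors shows that $e^{a^*(\alpha)}q^{2N}e^{a(\alpha)}$ is the right hand side of (2.1) times a conjugate of $q^{2N}$ by a Weyl operator.

The operator $\mathbf a:\operatorname{Dom}N^{1/2}\to\mathfrak h\otimes\Gamma(\mathfrak h)$ is defined by $\mathbf a\operatorname{Exp}f=f\otimes\operatorname{Exp}f$. For an orthogonal projection $Q$ on $\mathfrak h$ one has $I-\Gamma(Q)\le\mathrm d\Gamma(I-Q)$, and hence
$$
\|(I-\Gamma(Q))\Phi\|\le\|((I-Q)\otimes I)\mathbf a\Phi\|,\qquad\|\mathbf a\Phi\|=\|N^{1/2}\Phi\|.\tag{2.2}
$$

### 2.2 Quasi-compact semigroups

The growth bound of a strongly continuous semigroup is $\operatorname{gb}(U)=\lim_{t\to\infty}t^{-1}\log\|U_t\|$. The essential growth bound $\operatorname{gb_{ess}}(U)$ is defined in the same way with $\|U_t\|_{\rm ess}$, the distance from $U_t$ to the compact operators. For every $w>\operatorname{gb_{ess}}(U)$,
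$$
U_t=\sum_je^{z_jt}q_j(t)+O(e^{wt}).\tag{2.3}
$$
The sum is finite and runs over the eigenvalues $z_j$ of the generator with $\operatorname{Re}z_j\ge w$. Each $q_j$ is a non-zero polynomial with finite rank coefficients ([EN], Sections IV.2 and V.3).

Suppose that semigroups $U_t(p)$ depend norm-continuously on a parameter $p$ in a compact set, and are uniformly bounded for $t\le1$. Submultiplicativity and a finite covering show that
$$
\max_p\operatorname{gb}(U(p))=\lim_{t\to\infty}t^{-1}\log\max_p\|U_t(p)\|,\tag{2.4}
$$
the maximum on the left being attained.

### 2.3 Perturbation of KMS states

Let $\Omega$ be cyclic and separating for a von Neumann algebra, with modular operator $e^{-\beta L}$ and modular conjugation $J$. Let $V$ be self-adjoint and affiliated with the algebra. Assume that $L+V$ and $L+V-JVJ$ are essentially self-adjoint on their natural domains, and that $\Omega\in\operatorname{Dom}e^{-\beta V/2}$. Then the dynamics implemented by $L+V$ has a faithful normal $\beta$-KMS state ([DJP], Section 5). The assumptions hold automatically for bounded $V$.

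## 3 A particle in an array of reservoirs

### 3.1 Model and hypotheses

The particle has Hilbert space $\ell^2(\mathbb Z^d)$, $d\ge1$, position $X$ and quasi-momentum $P$. We denote by $n_x$ the projection onto $\delta_x$. The Hamiltonian $H_S=\varepsilon(P)$ has matrix elements $h(x-y)$, and the velocity is $v=i[H_S,X]=\nabla\varepsilon(P)$.

Each reservoir is described by a continuous spectral function $\rho\ge0$ and its correlation function $\psi$, where
$$
\rho(-s)=e^{-\beta s}\rho(s),\qquad\psi(t)=\int_{\mathbb R}e^{-its}\rho(s)\,\mathrm ds,\qquad0<\beta<\infty .
$$
The following hypotheses are in force throughout.

**(H1) Hopping.** The function $h$ is real and even, $h(0)=0$, and $\sum_xe^{\sigma|x|}|h(x)|<\infty$ for some $\sigma>0$. The support of $h$ generates the group $\mathbb Z^d$.

**(H2) Decay of correlations.** One has $\int(1+s^2)\rho(s)\,\mathrm ds<\infty$ and $|\psi(t)|\le Ce^{-\theta|t|}$ for some $\theta>0$.

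**(H3) Effective coupling.** $\rho(s)>0$ for $s\ne0$.

These conditions are invariant under $\rho\mapsto\lambda^2\rho$. We therefore absorb the coupling constant $\lambda\ne0$ into $\rho$.

**Example 3.1.** The hypotheses hold for nearest neighbor hopping and
$$
\rho(s)=\lambda^2\frac{s^ke^{-s^2}}{1-e^{-\beta s}},\qquad k=1,3,5,\dots,
$$
for all $\lambda\ne0$ and $\beta>0$. The case $k=1$ is the Ohmic reservoir.

We use the Araki-Woods representation [AW] in the form of [JP1], omitting field modes which do not couple to the particle. Let $\mathcal F=\Gamma(\ell^2(\mathbb Z^d)\otimes L^2(\mathbb R,\mathrm ds))$, with vacuum $\Omega$, and let $L=\mathrm d\Gamma(s)$. For $f\in L^2(\mathbb R)$ we write $f_{x,t}=\delta_x\otimes e^{its}f$. With $g=\rho^{1/2}$ one has
$$
(g_{x,t},g_{y,t'})=\delta_{xy}\psi(t-t').
$$
The reservoir algebra $\mathfrak M_R$ is generated by the operators $W(rg_{x,t})$, $r\in\mathbb R$. The vector $\Omega$ is cyclic and separating for $\mathfrak M_R$ and defines the thermal state $\omega_R$. Its modular operator is $e^{-\beta L}$. Its modular conjugation is $J_R=\Gamma(j)$, where $(jf)(s)=\overline{f(-s)}$.

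The coupled system lives on $\mathcal H=\ell^2(\mathbb Z^d)\otimes\mathcal F$, and its algebra is $\mathfrak M=\mathcal B(\ell^2(\mathbb Z^d))\bar\otimes\mathfrak M_R$. The dynamics is
$$
\tau^t(A)=e^{itK}Ae^{-itK},\qquad K=H_S+L+V,\qquad V=\sum_xn_x\otimes\varphi(g_{x,0}).
$$
Since $sg\in L^2$, Nelson's commutator theorem shows that $K_x=L+\varphi(g_{x,0})$ is essentially self-adjoint. The same is then true of $K=H_S+\bigoplus_xK_x$. We write $A_{xy}\in\mathcal B(\mathcal F)$ for the matrix elements of $A\in\mathcal B(\mathcal H)$.

### 3.2 Path expansion

A *source* is a compactly supported finite real measure $\mu$ on $\mathbb Z^d\times\mathbb R$. We denote by $\mu_t$ its translate by the time $t$, and set
$$
g_\mu=\int g_{x,t}\,\mathrm d\mu(x,t),\qquad w(\mu)=e^{\|g_\mu\|^2/2}W(g_\mu).
$$
The Weyl relations give $w(\mu)^*=w(-\mu)$ and
$$
w(\mu)w(\nu)=e^{-(g_\mu,g_\nu)}w(\mu+\nu),\qquad\omega_R(w(\mu))=1,\qquad e^{itL}w(\mu)e^{-itL}=w(\mu_t).\tag{3.1}
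$$

A *path* $\gamma:[0,t]\to\mathbb Z^d$ visits sites $x_0,\dots,x_n$ and jumps at times $t_1<\dots<t_n$. Its length is $|\gamma|=\sum_j|x_j-x_{j-1}|$. We identify $\gamma$ with the source $\delta_{\gamma(r)}\,\mathrm dr$. The van Hove groups $e^{itK_x}$ are explicit, and
$$
u(\gamma)\equiv e^{it_1K_{x_0}}e^{i(t_2-t_1)K_{x_1}}\cdots e^{i(t-t_n)K_{x_n}}=c(\gamma)w(\gamma)e^{itL},\tag{3.2}
$$
$$
c(\gamma)=\exp\Big(-\int_{0\le r\le r'\le t}\delta_{\gamma(r)\gamma(r')}\psi(r-r')\,\mathrm dr\,\mathrm dr'\Big).
$$
Let $\mathrm dm(\gamma)=\prod_jih(x_{j-1}-x_j)\,\mathrm dt_j$, summed over $n$ and over the visited sites. The Dyson series in $H_S$ reads
$$
(e^{itK})_{x'x}=\int_{\gamma:x'\to x}u(\gamma)\,\mathrm dm(\gamma),\qquad\int_{\gamma(0)=x'}e^{\sigma|\gamma|}\,\mathrm d|m|(\gamma)\le e^{Ct}.\tag{3.3}
$$
In particular $e^{itK}e^{-itL}\in\mathfrak M$, so $\tau$ preserves $\mathfrak M$.

### 3.3 Thermal equilibrium

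We denote by $T_z$ the translation by $z\in\mathbb Z^d$, on any of our spaces. On $\mathcal H$ it moves both the particle and the field, and it commutes with $K$. Let $\mathfrak M_0\subset\mathfrak M$ be the algebra of translation invariant observables. For $p\in\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, the space $\mathfrak M_p=\mathfrak M_0e^{ip\cdot X}$ is $\tau$-invariant and $\sigma$-weakly closed. The operators
$$
A(x,\mu)=\sum_zT_z\big(\delta_x(\delta_0,\,\cdot\,)\otimes w(\mu)\big)T_z^*\tag{3.4}
$$
span a $*$-subalgebra of $\mathfrak M_0$. Fejér summation over the diagonals of the matrix $(A_{xy})$ shows that this subalgebra is $\sigma$-weakly dense.

**Proposition 3.1.** *The algebra $\mathfrak M_0$ has a faithful normal $(\tau,\beta)$-KMS state $\omega_\beta$.*

**Proof.** An element $A\in\mathfrak M_0$ is determined by its column $(A_{x0})_x$, so $\delta_0\otimes\Omega$ is separating. It is cyclic by (3.4). The Tomita operator maps $\delta_x\otimes B\Omega$ to $\delta_{-x}\otimes T_{-x}B^*\Omega$. Hence the modular operator is $e^{-\beta L}$, and
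$$
J(\delta_x\otimes\Phi)=\delta_{-x}\otimes T_{-x}J_R\Phi,\qquad JVJ=I\otimes\varphi(jg_{0,0}).
$$
Both $L+V$ and $L+V-JVJ$ are direct sums of van Hove operators to which Nelson's theorem applies. Moreover $\Omega\in\operatorname{Dom}e^{-\beta\varphi(g_{0,0})/2}$. We apply Section 2.3 first to $V$ and then to the bounded operator $H_S$. $\square$

### 3.4 Diffusion and drift

Let $\varrho$ be a density matrix on $\ell^2(\mathbb Z^d)$ with $\sum_{x,y}e^{\sigma'(|x|+|y|)}|\varrho(x,y)|<\infty$ for some $\sigma'>0$. We set $\langle A\rangle_t=(\varrho\otimes\omega_R)(\tau^t(A))$.

**Theorem 3.2.** *Under Hypotheses (H1)–(H3) there is a real, positive definite matrix $D$, independent of $\varrho$, such that the following hold as $t\to\infty$.*

*(i) Uniformly in $x\in\mathbb Z^d$,*
$$
\langle n_x\rangle_t=\frac{e^{-x\cdot D^{-1}x/4t}}{(4\pi t)^{d/2}(\det D)^{1/2}}+O(t^{-(d+1)/2}).
$$
*All moments of $X/\sqrt t$ converge to those of the centered Gaussian law with covariance $2D$. Moreover $\langle X_iX_j\rangle_t=2D_{ij}t+O(1)$.*

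*(ii) For every bounded measurable function $b$ on $\mathbb T^d$,*
$$
|\langle b(P)\rangle_t-\omega_\beta(b(P))|\le Ce^{-ct}\|b\|_{L^2}.
$$

*(iii) The functions $C_{ij}(t)=\omega_\beta(\tau^t(v_i)v_j)$ decay exponentially in $|t|$, and*
$$
D_{ij}=\frac12\int_{\mathbb R}C_{ij}(t)\,\mathrm dt .
$$

A constant force $F\in\mathbb R^d$ is described by replacing $K$ with $K-F\cdot X$. We denote the corresponding expectations by $\langle\,\cdot\,\rangle_t^F$.

**Theorem 3.3.** *Under the same hypotheses there is $\delta>0$ such that the following hold for $|F|<\delta$.*

*(i) $\langle v\rangle_t^F$ converges exponentially fast to a limit $\bar v(F)$, independent of $\varrho$.*

*(ii) The law of $(X-t\bar v(F))/\sqrt t$ converges to a centered Gaussian law with covariance $2D(F)$, and $D(F)\to D$ as $F\to0$.*

*(iii) The Einstein relation $\bar v(F)=\beta DF+o(|F|)$ holds.*

## 4 Scattering theory

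For $\Phi\in\mathcal F$ and $p\in\mathbb T^d$, let $\Phi_p=(e^{ip\cdot z}T_z\Phi)_{z\in\mathbb Z^d}$ be the associated Bloch wave. By (3.3) the group $e^{itK}$ acts on bounded $\mathcal F$-valued sequences, and
$$
e^{itK}\Phi_p=(e^{itK(p)}\Phi)_p,\qquad K(p)=L+\varphi(g_{0,0})+\sum_zh(z)e^{ip\cdot z}T_z .
$$
The operator $K(p)$ is self-adjoint on $\mathcal F$. This section proves the following results.

**Proposition 4.1.** *For every $p\in\mathbb T^d$, the operator $K(p)$ has no eigenvalue.*

**Proposition 4.2.** *Let $Y\in\mathfrak M_p$ and $E\in\mathbb R$ satisfy $\tau^t(Y)=e^{iEt}Y$ for all $t$. Then $Y$ is a multiple of the identity. In particular, $Y=0$ unless $p=0$ and $E=0$.*

**Corollary 4.3.** *$\omega_\beta$ is the only normal $\tau$-invariant state on $\mathfrak M_0$. Moreover, $\omega_\beta(v)=0$ and $C_{ij}=C_{ji}$.*

### 4.1 Asymptotic fields

For $f\in L^2(\mathbb R)$ and $x\in\mathbb Z^d$, set
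$$
k_f(t)=\int e^{its}\overline{f(s)}g(s)\,\mathrm ds,\qquad W_t=e^{itK}W(f_{x,-t})e^{-itK}.
$$
Then
$$
\frac{\mathrm d}{\mathrm dt}W_t=2i\operatorname{Im}k_f(t)\,\tau^t(n_x)W_t .\tag{4.1}
$$
For $h=0$ this follows from (3.2) and the Weyl relations. The bounded operator $H_S$ commutes with Weyl operators, so it does not contribute to the derivative.

Differentiating (4.1) at $f=0$ and keeping the part anti-linear in $f$, we obtain the identity of forms on $\operatorname{Dom}N^{1/2}$
$$
a(f_{x,0})e^{-itK}=e^{-itK}a(f_{x,t})-i\int_0^tk_f(-r)\,e^{-irK}n_xe^{-i(t-r)K}\,\mathrm dr .\tag{4.2}
$$

We call $f$ *admissible* if $\bar fg\in C_0^\infty(\mathbb R\setminus\{0\})$. By (H3), every function in $C_0^\infty(\mathbb R\setminus\{0\})$ is of this form. For admissible $f$ one has $k_f\in L^1$, so the unitaries $W_\pm=\lim_{t\to\pm\infty}W_t$ exist in norm. By (4.1),
$$
W_+W_-^*=I+2i\int_{\mathbb R}\operatorname{Im}k_f(t)\,\tau^t(n_x)\,\mathrm dt+O(\|k_f\|_1^2).\tag{4.3}
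$$

### 4.2 Absence of stable Bloch waves

**Proof of Proposition 4.1.** Let $\Phi$ have finitely many quanta, let $E\in\mathbb R$, and set $\Psi=1_{\{E\}}(K(p))\Phi$. It suffices to show that $\Psi=0$.

Let $f$ be admissible. The sequence $a(f_{0,t})\Phi_p$ belongs to $\mathcal H$, and
$$
\|a(f_{0,t})\Phi_p\|^2=\sum_z\|a(f_{z,t})\Phi\|^2\longrightarrow0\qquad(|t|\to\infty).
$$
The convergence holds because the uniformly bounded one-particle operators $\sum_zf_{z,t}(f_{z,t},\,\cdot\,)$ tend strongly to zero.

Let $\Xi\in\mathcal H$ have finite support and finitely many quanta. Apply (4.2), with $x=0$, to a truncation of $\Phi_p$, and remove the truncation using (3.3). As $|t|\to\infty$ this gives
$$
\big(a^*(f_{0,0})\Xi,(e^{-it(K(p)-E)}\Phi)_p\big)=o(1)-i\int_0^tk_f(-r)\big(\Xi,e^{-ir(K-E)}\,\delta_0\otimes e^{-i(t-r)(K(p)-E)}\Phi\big)\,\mathrm dr .
$$
We take Cesàro limits as $t\to+\infty$ and as $t\to-\infty$. The mean ergodic theorem and dominated convergence yield, for both signs,
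$$
(a^*(f_{0,0})\Xi,\Psi_p)=-i\int_0^{\pm\infty}k_f(-r)\big(\Xi,e^{-ir(K-E)}\,\delta_0\otimes\Psi\big)\,\mathrm dr .
$$
Subtracting the two identities, we get $(\bar fg)(E-K)\,\delta_0\otimes\Psi=0$. This holds for all admissible $f$, so $(K-E)\,\delta_0\otimes\Psi=0$. The component of this equation at a site $x\ne0$ is $h(x)\Psi=0$. Hence $\Psi=0$. $\square$

### 4.3 Absence of conserved observables

**Lemma 4.4.** *The currents $i[H_S,n_x]$, $x\in\mathbb Z^d$, generate $\mathcal B(\ell^2(\mathbb Z^d))$ as a von Neumann algebra.*

**Proof.** The algebra $\mathfrak C$ which they generate contains
$$
[H_S,e^{iq\cdot X}]=e^{iq\cdot X}\big(\varepsilon(P+q)-\varepsilon(P)\big).
$$
Differentiating at $q=0$, we see that $\nabla\varepsilon(P)\in\mathfrak C$. For $q\ne0$ in $\mathbb T^d$, the analytic function $\varepsilon(\cdot+q)-\varepsilon$ is non-zero by (H1), hence non-zero almost everywhere. Polar decomposition then gives a unitary $e^{iq\cdot X}s_q(P)\in\mathfrak C$, where $s_q$ takes the values $\pm1$.

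Conjugation by this unitary shows that $\nabla\varepsilon(P+q)\in\mathfrak C$. Taking Fourier coefficients in $q$, we find that $\mathfrak C$ contains the shift by every $x$ in the support of $h$. It thus contains all bounded functions of $P$, and therefore all $e^{iq\cdot X}$. $\square$

**Proof of Proposition 4.2.** We first show that $Y$ commutes with $W_\pm$.

By Kaplansky's theorem there is a bounded sequence $B_n$ in the span of the operators (3.4) such that $R_n=Y-B_ne^{ip\cdot X}$ and $R_n^*$ tend strongly to zero. Both $R_n^*R_n$ and $R_nR_n^*$ belong to $\mathfrak M_0$. For any sequence of times $t_n$, invariance of $\omega_\beta$ gives
$$
\omega_\beta\big(\tau^{t_n}(R_n^*R_n+R_nR_n^*)\big)\to0 .
$$
A bounded sequence of positive operators tends strongly to zero if its expectations in a faithful normal state tend to zero. Consequently, for every $\Psi\in\mathcal H$,
$$
\lim_{n\to\infty}\sup_t\big(\|\tau^t(R_n)\Psi\|+\|\tau^t(R_n^*)\Psi\|\big)=0.\tag{4.4}
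$$
Since $[W_t,Y]=e^{-iEt}e^{itK}[W(f_{x,-t}),Y]e^{-itK}$, unit vectors $\Phi,\Psi$ satisfy
$$
|(\Phi,[W_t,Y]\Psi)|\le\|[W(f_{x,-t}),B_n]\|+\|\tau^t(R_n)\Psi\|+\|\tau^t(R_n^*)\Phi\| .
$$
For fixed $n$ the first term tends to zero as $|t|\to\infty$. This follows from the Riemann-Lebesgue lemma and the bound
$$
\|[W(f_{x,-t}),A(y,\mu)]\|\le2\|w(\mu)\|\max_z|(f_{x,-t},T_zg_\mu)|,
$$
in which only finitely many $z$ contribute. Together with (4.4), this proves $[W_\pm,Y]=0$.

Thus $Y$ commutes with $W_+W_-^*$. Apply (4.3) to $\epsilon f$ and $i\epsilon f$, and let $\epsilon\to0$. We obtain
$$
\int_{\mathbb R}k_f(t)\,[\tau^t(n_x),Y]\,\mathrm dt=0
$$
for all admissible $f$. Each matrix element of $[\tau^t(n_x),Y]$ is therefore a bounded function of $t$ whose Fourier transform is supported at $0$. Such a function is constant. Differentiating at $t=0$, we find that $Y$ commutes with $i[H_S,n_x]$.

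By Lemma 4.4, $Y=I\otimes Y_R$ with $Y_R\in\mathfrak M_R$. Since $Y\in\mathfrak M_p$, one has $T_zY_R\Omega=e^{-ip\cdot z}Y_R\Omega$. On $\mathcal F$, the operators $T_z$ converge weakly to the projection onto $\Omega$ as $|z|\to\infty$. Hence $Y_R\Omega\in\mathbb C\Omega$, and $Y_R$ is a scalar because $\Omega$ is separating. $\square$

**Proof of Corollary 4.3.** For $A\in\mathfrak M_0$, every $\sigma$-weak limit point of the time averages of $\tau^t(A)$ is invariant, hence equal to $\omega_\beta(A)I$. This proves uniqueness.

The complex conjugation $\Theta$ on $\mathcal H$ commutes with $K$, preserves $\mathfrak M_0$ and reverses $v$. The normal invariant state $A\mapsto\omega_\beta(\Theta A^*\Theta)$ must equal $\omega_\beta$. It follows that $\omega_\beta(v)=0$ and $C_{ij}(t)=\omega_\beta(v_j\tau^{-t}(v_i))=C_{ji}(t)$. $\square$

## 5 The memory semigroup

### 5.1 The memory space

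The one-particle generator $s$ has conjugate operator $i\partial_s$, whose spectral variable is a time. We describe a source by the correlations it produces at the particle, as a function of this time. We keep one half of the time axis and weight it exponentially.

The function $\psi$ extends holomorphically to the strip $-\beta<\operatorname{Im}\zeta<0$, and $\psi(t-i\beta)=\psi(-t)$. By (H2), the functions $\psi,\psi',\psi''$ are bounded on the closed strip. The Phragmén-Lindelöf principle gives $|\psi(\zeta)|\le Ce^{-\theta|\operatorname{Re}\zeta|}$. If $y$ is the distance from $\zeta$ to the edges of the strip, Cauchy's estimate then yields
$$
|\psi^{(k)}(\zeta)|\le C\min\big(1,y^{-2}e^{-\theta|\operatorname{Re}\zeta|}\big),\qquad k\le2 .
$$
The integral over $y$ of the square of this bound is $O(e^{-\theta|\operatorname{Re}\zeta|/2})$.

Fix $0<\kappa<\theta/4$ and let $\Sigma=\{\zeta\mid\operatorname{Re}\zeta>0,\ -\beta<\operatorname{Im}\zeta<0\}$. For functions on $\mathbb Z^d\times\Sigma$ which are holomorphic in $\zeta$, set
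$$
\|f\|^2=\sum_x\sum_{k=0}^2\int_\Sigma|\partial_\zeta^kf(x,\zeta)|^2e^{2\kappa\operatorname{Re}\zeta}\,\mathrm d^2\zeta .
$$
*In this section, $\mu$ denotes a source supported in $t\ge0$, and $\nu$ a source supported in $t\le0$.* The functions
$$
\xi_\mu(x,\zeta)=\int\psi(\zeta+t)\,\mu(\{x\}\times\mathrm dt)
$$
have finite norm. We denote their closed complex span by $\mathfrak k$, and set $\mathcal G=\Gamma(\mathfrak k)$. The space $\mathfrak k$ is an orthogonal sum over the sites.

By Sobolev's inequality, each $f\in\mathfrak k$ is continuous on $\bar\Sigma$ and satisfies $|f(x,\zeta)|\le Ce^{-\kappa\operatorname{Re}\zeta}\|f\|$. The shift $(S_tf)(x,\zeta)=f(x,\zeta+t)$ is a strongly continuous semigroup on $\mathfrak k$, with
$$
\|S_t\|\le e^{-\kappa t},\qquad S_t\xi_\mu=\xi_{\mu_t}.
$$
The two edges of $\Sigma$ carry the two orderings of the fields: for $r\ge0$,
$$
(g_\mu,g_{x,-r})=\xi_\mu(x,r),\qquad(g_{x,-r},g_\mu)=\xi_\mu(x,r-i\beta).\tag{5.1}
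$$
Define $\eta_\nu\in\mathfrak k$ by $(\eta_\nu,f)=-\int f(x,-t-i\beta)\,\mathrm d\nu(x,t)$. By (3.1) and (5.1),
$$
\omega_R(w(\nu)w(\mu))=(\operatorname{Exp}\eta_\nu,\operatorname{Exp}\xi_\mu).\tag{5.2}
$$

**Lemma 5.1.** *Each of the families $\{\operatorname{Exp}\xi_\mu\}$ and $\{\operatorname{Exp}\eta_\nu\}$ is total in $\mathcal G$.*

**Proof.** The $\xi_\mu$ and the $\eta_\nu$ form real subspaces. The first has dense complex span by definition. A function orthogonal to all $\eta_\nu$ vanishes on the lower edge of $\Sigma$, hence vanishes identically by Schwarz reflection. $\square$

### 5.2 Representation of the dynamics

For two paths of duration $t>0$, define an operator on $\mathcal G$ by
$$
Z(\gamma,\gamma')=c(\gamma)\overline{c(\gamma')}\,e^{(g_\gamma,g_{\gamma'})}\,e^{a^*(\xi_\gamma-\xi_{\gamma'})}\,\Gamma(S_t)\,e^{a(\eta)},\tag{5.3}
$$
where $\eta\in\mathfrak k$ is given by
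$$
(\eta,f)=\int_0^t\big[f(\gamma'(r),t-r)-f(\gamma(r),t-r-i\beta)\big]\,\mathrm dr .
$$
Either path may be replaced by the symbol $\emptyset$. This stands for the zero source, with $c(\emptyset)=1$, $u(\emptyset)=e^{itL}$ and no contribution to $\eta$. By (3.1), (3.2) and (5.1),
$$
u(\gamma)w(\mu)u(\gamma')^*=z\,w(\mu'),\qquad Z(\gamma,\gamma')\operatorname{Exp}\xi_\mu=z\operatorname{Exp}\xi_{\mu'},\tag{5.4}
$$
with the same number $z$ and the same source $\mu'=\mu_t+\gamma-\gamma'$. In particular, $Z$ is multiplicative under concatenation of paths.

**Lemma 5.2.** *Uniformly in the paths, $\|Z(\gamma,\gamma')\|\le e^{Ct}$ and $\|NZ(\gamma,\gamma')\|\le C_t$.*

**Proof.** The scalar factor in (5.3) is bounded by $e^{Ct}$, since $\psi\in L^1$. The norms of $\xi_\gamma$, $\xi_{\gamma'}$ and $\eta$ are at most $C(1-e^{-\kappa t})$. Write $\Gamma(S_t)=q^N\Gamma(e^{\kappa t}S_t)q^N$ with $q=e^{-\kappa t/2}$. The middle factor is a contraction, so (2.1) gives the first bound. The second follows in the same way from
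$$
q^{-N/2}e^{a^*(\alpha)}q^N=e^{a^*(q^{-1/2}\alpha)}q^{N/2}.\qquad\square
$$

We define $U_t$ on $\ell^2(\mathbb Z^d\times\mathbb Z^d;\mathcal G)$ and $G_t$ on $\ell^2(\mathbb Z^d;\mathcal G)$ by the kernels
$$
U_t(x',y';x,y)=\int_{\gamma:x'\to x}\int_{\gamma':y'\to y}Z(\gamma,\gamma')\,\mathrm dm(\gamma)\,\mathrm d\bar m(\gamma'),\qquad G_t(x',x)=\int_{\gamma:x'\to x}Z(\gamma,\emptyset)\,\mathrm dm(\gamma).
$$
By (3.3) and Lemma 5.2 these are semigroups of bounded operators, and $NU_t$ and $NG_t$ are bounded for $t>0$. They commute with translations. Their Bloch fibers act on $\mathcal K=\ell^2(\mathbb Z^d)\otimes\mathcal G$ and on $\mathcal G$ respectively:
$$
(U_t(p)\Phi)(x')=\sum_{x,z}e^{ip\cdot z}U_t(x',0;x+z,z)T_z\Phi(x),\qquad G_t(p)=\sum_ze^{ip\cdot z}G_t(0,z)T_z .
$$
The fibers are norm-analytic in $p$ for $|\operatorname{Im}p|<\sigma$. One has $\|U_t\|=\max_{p\in\mathbb T^d}\|U_t(p)\|$, and likewise for $G_t$. All these semigroups are strongly continuous: as $t\to0$, paths with a jump contribute $O(t)$, and constant paths are checked on exponential vectors.

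To $A=A(x,\mu)$ we associate the vector $\hat A=\delta_x\otimes\operatorname{Exp}\xi_\mu\in\mathcal K$. Let $\mathfrak D\subset\mathfrak M_0$ be the space of integrals $B=\int A\,\mathrm d\varsigma$ of such operators with $\int(\|A\|+\|\hat A\|)\,\mathrm d|\varsigma|<\infty$. Set $\hat B=\int\hat A\,\mathrm d\varsigma$. By (5.2),
$$
\omega_R(w(\nu)B_{x0})=(\delta_x\otimes\operatorname{Exp}\eta_\nu,\hat B).\tag{5.5}
$$
By Lemma 5.1, $\hat B$ therefore depends only on $B$, and the vectors $\hat B$ are dense in $\mathcal K$. We write $\mathbf 1=\hat I=\delta_0\otimes\operatorname{Exp}0$.

Integrating (5.4) over paths gives two identities for real $p$. First, for $B\in\mathfrak D$,
$$
B_{t,p}\equiv\tau^t(Be^{ip\cdot X})e^{-ip\cdot X}\in\mathfrak D,\qquad\hat B_{t,p}=U_t(p)\hat B .\tag{5.6}
$$
Second,
$$
(\Omega,w(\nu)e^{itK(p)}w(\mu)\Omega)=(\operatorname{Exp}\eta_\nu,G_t(p)\operatorname{Exp}\xi_\mu).\tag{5.7}
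$$

### 5.3 The spectral gap

The operator $U_t(p)$ can fail to be compact in two ways. A quantum may move away from the particle in phase space, which costs a factor $e^{-\kappa t}$. The two arguments of the kernel may also separate, after which they evolve independently. The next lemma makes this precise. Its proof is given in Appendix A.

**Lemma 5.3.** *There is a constant $C$ such that, for all $p\in\mathbb T^d$ and $t>0$,*
$$
\|G_{t+1}(p)\|_{\rm ess}\le Ce^{-\kappa t}\|G_t\|,\qquad\|U_{t+1}(p)\|_{\rm ess}\le Ce^{-\kappa t}\|U_t\|+C\Big(\sum_z\|G_t(0,z)\|\Big)^2 .
$$

**Theorem 5.4.** *(i) For $p\in\mathbb T^d\setminus\{0\}$ one has $\operatorname{gb}(U(p))<0$.*

*(ii) There is a bounded linear functional $\pi$ on $\mathcal K$ such that $\pi(\hat B)=\omega_\beta(B)$ for $B\in\mathfrak D$. The projection $\Pi=\mathbf 1\,\pi(\,\cdot\,)$ satisfies*
$$
\|U_t(0)-\Pi\|\le Ce^{-ct}.
$$

**Proof.** *Step 1: decay of $G_t$.* Suppose that $\operatorname{gb}(G)\ge0$. By (2.4) there is a $p$ with $\operatorname{gb}(G(p))=\operatorname{gb}(G)$. Lemma 5.3 gives $\operatorname{gb_{ess}}(G(p))\le\operatorname{gb}(G)-\kappa$. Hence the expansion (2.3) of $G_t(p)$ contains a term with $\operatorname{Re}z_j=\operatorname{gb}(G)$.

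By Lemma 5.1, this term contributes to one of the matrix elements (5.7). The mean square of that matrix element over $[0,T]$ then does not tend to zero as $T\to\infty$. By Wiener's theorem, this contradicts Proposition 4.1. Thus $\operatorname{gb}(G)<0$.

By (3.3) and Lemma 5.2, $\sum_{|z|>Mt}\|G_t(0,z)\|\le e^{(C-\sigma M)t}$. Each remaining term is at most $\|G_t\|$. Choosing $M$ large, we conclude that
$$
\sum_z\|G_t(0,z)\|\le Ce^{-ct}.
$$

*Step 2: quasi-compactness.* Lemma 5.3 now gives
$$
\operatorname{gb_{ess}}(U(p))\le\max(\operatorname{gb}(U)-\kappa,-c).
$$
By (5.5) and (5.6),
$$
\sup_{t\ge0}\big|(\delta_x\otimes\operatorname{Exp}\eta_\nu,U_t(p)\hat B)\big|\le\|w(\nu)\|\,\|B\| .\tag{5.8}
$$
If $\operatorname{gb}(U)>0$, then for some $p$ the expansion (2.3) of $U_t(p)$ contains an exponentially growing term. This contradicts (5.8) and Lemma 5.1. Hence $\operatorname{gb}(U)\le0$, and $\operatorname{gb_{ess}}(U(p))<0$ for all $p$.

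The bound (5.8) also forces the polynomials attached to imaginary eigenvalues to be constant. Thus, for each $p$,
$$
U_t(p)=\sum_je^{iE_jt}\Pi_j+O(e^{-ct}),
$$
with finitely many distinct real $E_j$.

*Step 3: the peripheral spectrum.* For $B\in\mathfrak D$, let $Y$ be a $\sigma$-weak limit point, as $T\to\infty$, of
$$
\frac1T\int_0^Te^{-iE_jt}\tau^t(Be^{ip\cdot X})\,\mathrm dt .
$$
Then $Y\in\mathfrak M_p$ and $\tau^t(Y)=e^{iE_jt}Y$. By (5.5) and (5.6),
$$
(\delta_x\otimes\operatorname{Exp}\eta_\nu,\Pi_j\hat B)=\omega_R(w(\nu)Y_{x0}).
$$
By Proposition 4.2, $\Pi_j=0$ unless $p=0$ and $E_j=0$. This last case does occur, since $U_t(0)\mathbf 1=\mathbf 1$. There $Y=\omega_\beta(B)I$, so that $\Pi_j\hat B=\omega_\beta(B)\mathbf 1$. $\square$

## 6 Diffusion and the Einstein relation

### 6.1 The leading eigenvalue

In the presence of a force, the integrand defining $U_t$ acquires the phase
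$$
\exp\Big(-iF\cdot\int_0^t(\gamma(r)-\gamma'(r))\,\mathrm dr\Big).\tag{6.1}
$$
This phase is translation invariant. We obtain semigroups $U_t^F(p)$ which satisfy (5.6) for the forced dynamics. In particular $U_t^F(0)\mathbf 1=\mathbf 1$. Below, $X$ and $v$ also denote the corresponding operators on the first factor of $\mathcal K$.

**Lemma 6.1.** *There is $\delta>0$ such that, uniformly for real $|F|<\delta$ and complex $|p|<\delta$,*
$$
U_t^F(p)=e^{-t\mathcal E_F(p)}\Pi_F(p)+O(e^{-ct}).
$$
*The numbers $\mathcal E_F(p)$ and the rank one projections $\Pi_F(p)$ are analytic in $p$ and uniformly bounded. One has $\mathcal E_F(0)=0$ and $\Pi_F(0)=\mathbf 1\,\pi_F(\,\cdot\,)$, with $\pi_0=\pi$. As $F\to0$, $\mathcal E_F(p)\to\mathcal E_0(p)$ and $\Pi_F(p)\to\Pi_0(p)$ strongly.*

**Proof.** The phase (6.1) differs from $e^{-itF\cdot(\gamma(0)-\gamma'(0))}$ by at most $t|F|(|\gamma|+|\gamma'|)$. Hence, for $p$ near $0$,
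$$
\|U_t^F(p)-e^{-itF\cdot X}U_t(p)\|\le C_t|F|.\tag{6.2}
$$
Given $\epsilon>0$, choose $T$ with $\|U_T(0)-\Pi\|<\epsilon$. Since $X\mathbf 1=0$, one has $e^{-iTF\cdot X}\Pi=\Pi$. Therefore $\|U_T^F(p)-\Pi\|<2\epsilon$ for small $F$ and $p$.

If $\epsilon$ is small enough, the spectrum of $U_T^F(p)$ consists of a simple eigenvalue in $|z-1|<1/4$ and a subset of $|z|<1/4$. The resolvent is uniformly bounded on both circles. Let $\Pi_F(p)$ be the Riesz projection of the simple eigenvalue. It commutes with the semigroup, which acts on its range as $e^{-t\mathcal E_F(p)}$ and decays exponentially on its kernel.

For $0\le t\le T$, the function $e^{-t\mathcal E_F(p)}=\operatorname{tr}(U_t^F(p)\Pi_F(p))$ is analytic, uniformly bounded, and equal to $1$ at $p=0$. After decreasing $\delta$, it follows that $\mathcal E_F$ is analytic and uniformly bounded. Finally, (6.2) shows that $U_T^F(p)\to U_T(p)$ strongly as $F\to0$. So do the resolvents on the two circles, which proves the last assertion. $\square$

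For $Y\in\mathfrak M_p$ one has $\omega_R(Y_{xy})=e^{ip\cdot y}\omega_R(Y_{x-y,0})$. Thus (5.5) and (5.6) give, for $B\in\mathfrak D$,
$$
\langle Be^{ip\cdot X}\rangle_t^F=\sum_{x,y}\varrho(y,x)\,e^{ip\cdot y}\,(\delta_{x-y}\otimes\operatorname{Exp}0,U_t^F(p)\hat B).\tag{6.3}
$$
In particular, the characteristic function $\chi_t^F(p)=\langle e^{ip\cdot X}\rangle_t^F$ extends analytically to a fixed complex neighborhood of $0$. There
$$
\chi_t^F(p)=\alpha_F(p)e^{-t\mathcal E_F(p)}+O(e^{-ct}),\tag{6.4}
$$
where $\alpha_F$ is analytic and $\alpha_F(0)=1$. By Cauchy's estimate, (6.4) may be differentiated in $p$.

### 6.2 Proof of Theorem 3.2

We set $F=0$ and drop this index.

(i) For $\varrho=n_0$, inversion symmetry shows that $\chi_t$ is real and even on real $p$. By (6.4) the same holds for $\mathcal E$. Hence
$$
\mathcal E(p)=p\cdot Dp+O(|p|^4)
$$
with a real symmetric matrix $D$. Differentiating (6.4) twice gives $\langle X_iX_j\rangle_t=2D_{ij}t+O(1)$, so $D\ge0$.

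Suppose that $k\cdot Dk=0$ for a unit vector $k$. Then $\langle(k\cdot X)^2\rangle_t$ is bounded, and $\operatorname{Re}\chi_t(\epsilon k)\ge1-C\epsilon^2$ for all $t$. For small $\epsilon>0$ this contradicts (6.3) and Theorem 5.4 (i). Thus $D$ is positive definite.

By (6.4), $\chi_t(p/\sqrt t)\to e^{-p\cdot Dp}$ locally uniformly in $p\in\mathbb C^d$. This proves the convergence of moments.

For small real $p$ we have
$$
|\chi_t(p)-e^{-tp\cdot Dp}|\le C(|p|+t|p|^4)e^{-ct|p|^2}+Ce^{-ct}.
$$
Outside a neighborhood of $0$ in $\mathbb T^d$, Theorem 5.4 (i) and (2.4) give $|\chi_t(p)|\le Ce^{-ct}$ uniformly. Fourier inversion yields the local limit theorem.

(ii) If $b$ is a trigonometric polynomial, then $b(P)\in\mathfrak D$, and the norm of the associated vector is a fixed multiple of $\|b\|_{L^2}$. The estimate follows from (6.3) and Theorem 5.4 (ii). Fejér approximation extends it to bounded $b$.

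(iii) For $B\in\mathfrak D$ one has $v_jB\in\mathfrak D$, with vector $v_j\hat B$. By Corollary 4.3, $\pi(\hat v_i)=0$. Hence
$$
\|U_t(0)\hat v_i\|\le Ce^{-ct}.\tag{6.5}
$$
It follows that $\omega_\beta(v_j\tau^t(v_i))=\pi(v_jU_t(0)\hat v_i)$ decays exponentially as $t\to+\infty$. This quantity equals both $\overline{C_{ij}(t)}$ and $C_{ji}(-t)$, which proves the decay of $C$.

For real $p$, the unitary $u_p=\tau^t(e^{ip\cdot X})e^{-ip\cdot X}$ has the norm expansion
$$
u_p=I+i\int_0^t\tau^r(p\cdot v)\,\mathrm dr+O(|p|^2)
$$
at fixed $t$. By (5.6),
$$
\omega_\beta\big((I-u_p)^*(I-u_p)\big)=2-2\operatorname{Re}\pi(U_t(p)\mathbf 1).
$$
We compare the terms of second order in $p$, using Lemma 6.1 on the right hand side. This gives
$$
\int_0^t\!\!\int_0^tp\cdot C(r-r')p\,\mathrm dr\,\mathrm dr'=2t\,p\cdot Dp+O(1).
$$
Divide by $t$ and let $t\to\infty$. Since $C$ and $D$ are symmetric, the Green-Kubo formula follows. $\square$

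### 6.3 Proof of Theorem 3.3

(i) This follows from (6.3) and Lemma 6.1, with $\bar v_i(F)=\pi_F(\hat v_i)$.

(ii) Since $\frac{\mathrm d}{\mathrm dt}\langle X\rangle_t^F=\langle v\rangle_t^F$, Formula (6.4) shows that
$$
\mathcal E_F(p)=-i\bar v(F)\cdot p+p\cdot D(F)p+O(|p|^3)
$$
for a symmetric matrix $D(F)$. The same formula shows that $2D(F)$ is the limit of the covariance of $X/\sqrt t$, and that the characteristic function of $(X-t\bar v(F))/\sqrt t$ tends to $e^{-p\cdot D(F)p}$. Lemma 6.1 and Vitali's theorem give $D(F)\to D$.

(iii) The path expansion gives $\|e^{\sigma|X|/2}U_t(0)\hat v_i\|\le Ce^{Ct}$. Interpolating with (6.5), we obtain
$$
\|X_jU_t(0)\hat v_i\|\le Ce^{-ct}.\tag{6.6}
$$
The fundamental theorem of calculus, applied to the phase (6.1), yields Duhamel's formula
$$
U_t^F(0)\hat v_i-U_t(0)\hat v_i=-i\int_0^tU_{t-r}^F(0)\,(F\cdot X)\,U_r(0)\hat v_i\,\mathrm dr .
$$
Apply $\pi_F$, which is invariant under $U_t^F(0)$, and let $t\to\infty$. The functionals $\pi_F$ are uniformly bounded and converge pointwise to $\pi$ as $F\to0$. By (6.5) and (6.6) it follows that $\bar v(F)=MF+o(|F|)$, where
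$$
M_{ij}=\int_0^\infty R_{ij}(t)\,\mathrm dt,\qquad R_{ij}(t)=-i\pi(X_jU_t(0)\hat v_i).
$$

The commutator $[X_j,\tau^t(v_i)]$ belongs to $\mathfrak D$, with vector $X_jU_t(0)\hat v_i$. Thus $R_{ij}(t)=\omega_\beta(i[\tau^t(v_i),X_j])$. Insert $X_j=\tau^t(X_j)-\int_0^t\tau^r(v_j)\,\mathrm dr$. The invariance of $\omega_\beta$ and the symmetry of $C$ give
$$
R'(t)=-i\big(C(t)-C(-t)\big).
$$
By (6.6), $R$ decays exponentially. An integration by parts therefore yields
$$
M=i\int_{\mathbb R}t\,C(t)\,\mathrm dt=\tilde C'(0),\qquad\tilde C(s)=\int_{\mathbb R}e^{ist}C(t)\,\mathrm dt .
$$
Since $C$ is symmetric, the KMS condition reads $\tilde C(-s)=e^{-\beta s}\tilde C(s)$. Its derivative at $s=0$ is $\tilde C'(0)=\frac\beta2\tilde C(0)$. By Theorem 3.2 (iii), $M=\beta D$. $\square$

## A Proof of Lemma 5.3

Fix $t>0$. On $\ell^2(\mathbb Z^d\times\mathbb Z^d;\mathcal G)$, let $1_R$ be the projection onto the components with $|x-y|\le R$.

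### A.1 Quanta far from the particle

Let $Q$ be a finite rank orthogonal projection on $\mathfrak k$. Let $\mathcal Q$ be the projection which acts on the component $(x,y)$ as $\Gamma(T_yQT_y^*)$. Evaluating (5.3) on exponential vectors, we find
$$
\mathbf a\,Z(\gamma,\gamma')=\big(S_t\otimes Z(\gamma,\gamma')\big)\mathbf a+(\xi_\gamma-\xi_{\gamma'})\otimes Z(\gamma,\gamma').
$$
This identity extends to $\operatorname{Dom}N^{1/2}$. After integration over paths, the first term on the right becomes $(S_t\otimes U_t)\mathbf a$. We estimate the second by Schur's test. With (2.2) we obtain, for $\Phi\in\operatorname{Dom}N^{1/2}$,
$$
\|1_R(I-\mathcal Q)U_t\Phi\|\le e^{-\kappa t}\|U_t\|\,\|N^{1/2}\Phi\|+\epsilon(Q)\|\Phi\|,\tag{A.1}
$$
where
$$
\epsilon(Q)=e^{Ct}\sum_{|x'|\le R}\int_{\gamma(0)=x'}\int_{\gamma'(0)=0}\|(I-Q)(\xi_\gamma-\xi_{\gamma'})\|\,\mathrm d|m|(\gamma)\,\mathrm d|m|(\gamma').
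$$
For fixed $R$ and $t$, dominated convergence gives $\epsilon(Q)\to0$ as $Q\uparrow I$.

### A.2 Separated paths

We claim that
$$
\limsup_{R\to\infty}\|(I-1_R)U_t\|\le\Big(\sum_z\|G_t(0,z)\|\Big)^2 .\tag{A.2}
$$
Let $U_t^{(l)}$ and $G_t^{(l)}$ be defined by restricting each path to $|\gamma|\le l$. By (3.3) and Lemma 5.2, the Schur bounds on the discarded parts tend to zero as $l\to\infty$.

Suppose that $|x'-y'|>2l$, and let $\Lambda$ be the ball of radius $l$ around $x'$. The path $\gamma$ stays in $\Lambda$ and $\gamma'$ stays in its complement, so $(g_\gamma,g_{\gamma'})=0$. In the factorization $\mathcal G=\mathcal G_\Lambda\otimes\mathcal G_{\Lambda^c}$, Formula (5.3) takes the form
$$
Z(\gamma,\gamma')=Z_1(\gamma)\otimes Z_2(\gamma'),\qquad Z(\gamma,\emptyset)=Z_1(\gamma)\otimes\Gamma(S_t),\qquad Z(\emptyset,\gamma')=\Gamma(S_t)\otimes Z_2(\gamma').
$$
The map $(\mathcal Cf)(x,\zeta)=\overline{f(x,\bar\zeta-i\beta)}$ is anti-unitary and fixes every $\xi_\mu$. Taking the adjoint of the first identity in (5.4), we see that $\Gamma(-\mathcal C)$ conjugates $Z(\gamma',\emptyset)$ into $Z(\emptyset,\gamma')$. Since $\|\Gamma(S_t)\|=1$, it follows that
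$$
\|U_t^{(l)}(x',y';x,y)\|=\|G_t^{(l)}(x',x)\|\,\|G_t^{(l)}(y',y)\| .
$$
Apply Schur's test for $R>2l$, and let $l\to\infty$. This proves (A.2).

### A.3 Conclusion

The projection $\mathcal P=1_R\,\mathcal Q\,1_{[0,n]}(N)$ commutes with translations. Its Bloch fiber is independent of $p$ and has finite rank. Hence
$$
\|U_{t+1}(p)\|_{\rm ess}\le\|(I-\mathcal P)U_tU_1\| .
$$
We decompose
$$
I-\mathcal P=(I-1_R)+1_R(I-\mathcal Q)+1_R\,\mathcal Q\,1_{]n,\infty[}(N).
$$
By (A.1),
$$
\|U_{t+1}(p)\|_{\rm ess}\le\|(I-1_R)U_t\|\,\|U_1\|+e^{-\kappa t}\|U_t\|\,\|N^{1/2}U_1\|+\epsilon(Q)\|U_1\|+n^{-1}\|NU_{t+1}\| .
$$
Let $n\to\infty$, then $Q\uparrow I$, and finally $R\to\infty$. With (A.2), this proves the bound on $U_{t+1}(p)$.

For $G_{t+1}(p)$ we repeat the argument with $\gamma'=\emptyset$, letting $\mathcal Q$ act on the component $x$ as $\Gamma(T_xQT_x^*)$. The projection $1_R$ and the term (A.2) are then absent. $\square$

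## References

[AEGSS] Avron, J.E., Elgart, A., Graf, G.M., Sadun, L., Schnee, K.: Adiabatic charge pumping in open quantum systems. Commun. Pure Appl. Math. **57**, 528–561 (2004).

[AW] Araki, H., Woods, E.J.: Representations of the canonical commutation relations describing a nonrelativistic infinite free Bose gas. J. Math. Phys. **4**, 637–662 (1963).

[BP] Ben Sâad, R., Pillet, C.-A.: A geometric approach to the Landauer-Büttiker formula. arXiv:1402.1480 (2014).

[DG] Dereziński, J., Gérard, C.: Asymptotic completeness in quantum field theory. Massive Pauli-Fierz Hamiltonians. Rev. Math. Phys. **11**, 383–450 (1999).

[DJP] Dereziński, J., Jakšić, V., Pillet, C.-A.: Perturbation theory of $W^*$-dynamics, Liouvilleans and KMS-states. Rev. Math. Phys. **15**, 447–489 (2003).

[dRF] De Roeck, W., Fröhlich, J.: Diffusion of a massive quantum particle coupled to a quasi-free thermal medium. Commun. Math. Phys. **303**, 613–707 (2011).

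[dRFP] De Roeck, W., Fröhlich, J., Pizzo, A.: Quantum Brownian motion in a simple model system. Commun. Math. Phys. **293**, 361–398 (2010).

[dRFS] De Roeck, W., Fröhlich, J., Schnelli, K.: Quantum diffusion with drift and the Einstein relation I, II. J. Math. Phys. **55**, 075206, 075207 (2014).

[dRK] De Roeck, W., Kupiainen, A.: Diffusion for a quantum particle coupled to phonons in $d\ge3$. Commun. Math. Phys. **323**, 889–973 (2013).

[EN] Engel, K.-J., Nagel, R.: *One-Parameter Semigroups for Linear Evolution Equations.* Springer, New York (2000).

[Er] Erdős, L.: Linear Boltzmann equation as the long time dynamics of an electron weakly coupled to a phonon field. J. Stat. Phys. **107**, 1043–1127 (2002).

[FKM] Ford, G.W., Kac, M., Mazur, P.: Statistical mechanics of assemblies of coupled oscillators. J. Math. Phys. **6**, 504–515 (1965).

[FS] Fröhlich, J., Schenker, J.: Quantum Brownian motion induced by thermal noise in the presence of disorder. J. Math. Phys. **57**, 023305 (2016).

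[FV] Feynman, R.P., Vernon, F.L.: The theory of a general quantum system interacting with a linear dissipative system. Ann. Phys. **24**, 118–173 (1963).

[HH] Hennion, H., Hervé, L.: *Limit Theorems for Markov Chains and Stochastic Properties of Dynamical Systems by Quasi-Compactness.* Lecture Notes in Mathematics **1766**, Springer, Berlin (2001).

[HK] Høegh-Krohn, R.: Asymptotic fields in some models of quantum field theory I. J. Math. Phys. **9**, 2075–2080 (1968).

[JP1] Jakšić, V., Pillet, C.-A.: On a model for quantum friction II. Fermi's golden rule and dynamics at positive temperature. Commun. Math. Phys. **176**, 619–644 (1996).

[JP2] Jakšić, V., Pillet, C.-A.: Ergodic properties of classical dissipative systems I. Acta Math. **181**, 245–282 (1998).

[KS] Kang, Y., Schenker, J.: Diffusion of wave packets in a Markov random potential. J. Stat. Phys. **134**, 1005–1022 (2009).

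[Pi] Pillet, C.-A.: Some results on the quantum dynamics of a particle in a Markovian potential. Commun. Math. Phys. **102**, 237–254 (1985).

[TK] Tanimura, Y., Kubo, R.: Time evolution of a quantum system in contact with a nearly Gaussian-Markoffian noise bath. J. Phys. Soc. Jpn. **58**, 101–114 (1989).
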